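\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[The singular set of the $n$-harmonic flow]{The singular set of the $n$-harmonic flow on $n$-manifolds need not be finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Since the work of Hungerb\"uhler \cite{Hung}, it has been an open question whether the $n$-harmonic map flow on a closed $n$-manifold has only finitely many singular points at a singular time. We show that the answer is negative. For every $n\geq 37$ and every Jordan curve $\Gamma$ in a great two-sphere of $S^n$, we construct a smooth metric on $S^n$, arbitrarily close to the round one, and a flow into the round sphere $S^n$ whose singular set at the first singular time is exactly $\Gamma$. The curve is traced out in finite time by a single bubble.
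\end{abstract}

\maketitle

\section{Introduction}

Consider a closed Riemannian manifold $(M,g)$ of dimension $n$ and a closed submanifold $N$ of $\R^L$ with second fundamental form $A_N$. The $n$-energy of a map $u:M\to N$ is the conformally invariant integral
\[E(u)=\int_M e(u)\,dv,\qquad e(u)=\frac1n|du|^n.\]
Its critical points are the $n$-harmonic maps. Its $L^2$-gradient flow is the $n$-harmonic map flow
\begin{equation}\label{flow}
\p_tu=\tau(u):=\dv V+|du|^{n-2}A_N(u)(du,du),\qquad V=|du|^{n-2}du.
\end{equation}

For $n=2$ this is the flow of Eells and Sampson \cite{ES}. Struwe \cite{St} constructed a global weak solution with finitely many singular points, and Chang, Ding and Ye \cite{CDY} showed that such points do occur. In 1997, Hungerb\"uhler \cite{Hung} extended the existence theory to $n\geq3$. We state the part of his result that we need.

\begin{definition}
A weak solution $u$ of \eqref{flow} is \emph{regular} on $M\times[0,T)$ if $du$ is continuous for $t>0$ and if, for each $T'<T$, we have $du\in L^\infty$ and $\p_tu,\nabla V\in L^2$ on $M\times(0,T')$.
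\end{definition}

By \cite{Hung}, each smooth $u_0$ is the initial value of a regular solution on a maximal interval $[0,T)$. There is $\eps_1=\eps_1(M,g,N)>0$ such that, if $T<\infty$, the closed set
\begin{equation}\label{sing}
\Sigma=\Big\{x\in M:\ \limsup_{t\nearrow T}\int_{B_R(x)}e(u(t))\,dv\geq\eps_1\ \text{ for all }R>0\Big\}
\end{equation}
is not empty, and $du$ is locally H\"older continuous on $(M\setminus\Sigma)\times(0,T]$. We call $\Sigma$ the \emph{singular set}. It does not change if $\eps_1$ is decreased. The flow continues past $T$ as a weak solution with finitely many singular times.

Two questions were left open. The first is whether $T$ can be finite. Chen, Cheung, Choi and Law \cite{CCCL} gave an example for $n=3$, and Cheung and Hong \cite{CH} gave examples for all $n\geq3$. The second is whether $\Sigma$ must be finite, as in Struwe's theorem. It is recorded as open in \cite{CH} and \cite{Hong}. It led Hong \cite{Hong} to introduce a different equation, the rectified $n$-harmonic flow, for which he proved finiteness. For the flat domain $\R^n$, a finiteness statement is announced by Misawa \cite{Mi}. The obstacle to Struwe's argument is that the flux of energy involves $|du|^{n-1}|\p_tu|$, which the energy inequality does not control when $n>2$.

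In this paper we answer the second question. First, we note what remains of Struwe's argument in general.

\begin{theorem}\label{components}
If $T<\infty$, then $\Sigma$ has at most $E(u_0)/\eps_1$ connected components.
\end{theorem}

Our main result is that a component need not be a point. Let $E_*=n^{n/2-1}|S^n|$ be the energy of the identity of the round sphere.

\begin{theorem}\label{main}
Let $n\geq37$ and let $\Gamma$ be a Jordan curve in a great sphere $S^2\subset S^n$. Every $C^\infty$-neighborhood of the round metric contains a smooth metric $g$ with the following property. There is a M\"obius transformation $u_0$ such that the $n$-harmonic map flow from $(S^n,g)$ into the round sphere $S^n$ with initial value $u_0$ has a finite first singular time $T$, and:

\textbf{(i)} (Singular set) $\Sigma=\Gamma$.

\textbf{(ii)} (Wandering bubble) There is a continuous path $a:[0,T)\to S^2$, whose set of limit points as $t\nearrow T$ is $\Gamma$, such that in the sense of measures
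\[e(u(t))\,dv-E_*\delta_{a(t)}\rightharpoonup e(u(T))\,dv\qquad\text{as }t\nearrow T.\]
Moreover, $T$ and $E(u_0)-E_*$ can be taken arbitrarily small.
\end{theorem}

Thus $\Sigma$ can be a circle, and it can have any Hausdorff dimension in $[1,2]$, although the data are smooth and the energy suffices for only one bubble. The energy measures have no limit at time $T$, and the blow-up point depends on the sequence of times. A bubble can enter a region of small energy arbitrarily fast, so Struwe's local energy inequality has no analogue on general closed manifolds of these dimensions.

The mechanism is as follows. We choose $g$ so that a bubble with center $a\in S^2$ and scale $\lambda$ has energy approximately
\[E_*+w(a)^8F(\lambda/w(a)).\]
Here $F$ is a polynomial with a positive local minimum, and $w$ is a smooth function that decreases to zero along a spiral approaching $\Gamma$. The scale is trapped at the local minimum of $F$, so the bubble can lose energy only by following the spiral. In high dimensions, moving a small bubble costs very little in $L^2$, and the whole spiral is covered in finite time.

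Two features of this construction have known sources. A local minimum in the scale is produced by multiplying a quadratic tensor of Weyl type by a polynomial, as in Brendle's work on the Yamabe equation \cite{B}. Spiraling gradient lines of flat functions are classical \cite{PM}. Topping \cite{T} placed such a function on the target to obtain winding singularities for $n=2$, where the singular point in the domain stays fixed.

The main difficulty is that the barrier around the local minimum disappears as $w(a)\to0$. The energy that the bubble has left behind can then far exceed the barrier, so the total energy cannot keep the bubble trapped. We use instead a weighted energy that decays away from $S^2$. We prove that it is monotone, and that it relaxes to the bottom of the well faster than the bubble can move. For $n=2$, weighted energies and truncation near a bubble are used for a different purpose in \cite{RWW}.

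The paper is arranged as follows. Section 2 contains general estimates and the proof of Theorem \ref{components}. The metric is constructed in Section 3, and the weighted energy is studied in Section 4. Theorem \ref{main} is proved in Section 5.

\section{Some estimates for the $n$-harmonic map flow}

\begin{lem}\label{energy}
Let $u$ be a regular solution. Then $t\mapsto u(t)$ is continuous in $W^{1,n}$. For each Lipschitz function $\phi$, the integral $\int\phi\,e(u)\,dv$ is locally absolutely continuous on $[0,T)$, and
\begin{equation}\label{enid}
-\frac d{dt}\int_M\phi\,e(u)\,dv=\int_M\big(\phi|\tau|^2+\tau\cdot V(\nabla\phi)\big)\,dv.
\end{equation}
Moreover, a regular solution is determined by its initial value.
\end{lem}

\begin{proof}
By linearity we may take $\phi>0$. Then $v\mapsto\int\phi\,e(v)\,dv$ is convex and lower semicontinuous on $L^2(M,\R^L)$. Its subgradient $-\dv(\phi V)$ along $u$ is square integrable in space and time. The chain rule \cite[Lemme 3.3]{Br} gives \eqref{enid}. Continuity of the energy and weak continuity of $u(t)$ give continuity in $W^{1,n}$.

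If $u_1,u_2$ are regular solutions, put $h=u_1-u_2$ and $k=|du_1|+|du_2|$. Then
\[\frac d{dt}\int|h|^2+c\int k^{n-2}|dh|^2\leq C\int\big(k^{n-1}|dh||h|+k^n|h|^2\big).\]
Since $k$ is bounded, the inequalities of Young and Gronwall give uniqueness.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{components}}]
If $\Sigma$ has at least $k$ components, it is the union of $k$ disjoint nonempty compact sets $\Sigma_i$. Choose cut-off functions $\phi_i$ with disjoint supports and $\phi_i=1$ near $\Sigma_i$. On the support of $\nabla\phi_i$, the differential $du$ is bounded up to time $T$. By \eqref{enid}, $\int\phi_ie(u(t))\,dv$ has a limit as $t\nearrow T$. By \eqref{sing}, this limit is at least $\eps_1$. Hence $k\eps_1\leq E(u_0)$.
\end{proof}

From now on $N=S^n\subset\R^{n+1}$, so that
\begin{equation}\label{cons}
\tau=\dv V+|du|^nu,\qquad \dv(u\wedge V)=u\wedge\tau.
\end{equation}
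The next lemma is a weighted form of the computation in \cite[Lemma 2.2]{CH}, in which we keep the constants. Put $G=|V|=|du|^{n-1}$ and $P_{ij}=\nabla_iu\cdot\nabla_ju/|du|^2$, with $P=0$ where $du=0$. The eigenvalues of $P$ lie in $[0,1]$.

\begin{lem}\label{bochner}
Let $u\in C^1(M,S^n)$ and $V\in W^{1,2}$. For each Lipschitz function $\phi$,
\begin{equation}\label{boch}
\begin{split}
\int\big(\phi|\tau|^2+\tau\cdot V(\nabla\phi)\big)dv={}&\int\phi\big(\nabla_iV_j\cdot\nabla_jV_i+\mathrm{Ric}(V,V)-|du|^2G^2\big)dv\\
&+\int\frac G{n-1}\big\langle(1+(n-2)P)\nabla G,\nabla\phi\big\rangle dv.
\end{split}
\end{equation}
Almost everywhere, $\nabla_iV_j\cdot\nabla_jV_i\geq c|\nabla V|^2$ and
\begin{equation}\label{kato}
\nabla_iV_j\cdot\nabla_jV_i\geq\frac{\langle(2n-3+(n-2)^2P)\nabla G,\nabla G\rangle}{(n-1)^2}.
\end{equation}
If $R$ and the energy of $u$ on a ball $B_{2R}$ are small enough, then
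\begin{equation}\label{second}
\|\nabla V\|_{L^2(B_R)}+R^{-1}\|V\|_{L^2(B_R)}\leq C\|\tau\|_{L^2(B_{2R})}+CR^{-1-n/2}\|V\|_{L^1(B_{2R})}.
\end{equation}
\end{lem}

\begin{proof}
Two integrations by parts give
\[\int\big(\phi|\dv V|^2+\dv V\cdot V(\nabla\phi)\big)=\int\phi\big(\nabla_iV_j\cdot\nabla_jV_i+\mathrm{Ric}(V,V)\big)+\int\nabla_i\phi\,V_j\cdot\nabla_jV_i\]
for smooth fields $V$, and by density for $V\in W^{1,2}$. In our case $|\dv V|^2=|\tau|^2+|du|^2G^2$ and $\dv V\cdot V=\tau\cdot V$.

On $\{du=0\}$ we have $\nabla V=0$ almost everywhere. On the open set where $k=|du|>0$, we have $u\in W^{2,2}_{loc}$, and
\begin{align*}
\nabla_iV_j\cdot\nabla_jV_i&=k^{2n-4}\big(|\nabla^2u|^2+2(n-2)|\nabla k|^2+(n-2)^2\langle P\nabla k,\nabla k\rangle\big),\\
V_j\cdot\nabla_jV_i&=k^{2n-3}\big(\nabla_ik+(n-2)P_{ij}\nabla_jk\big).
\end{align*}
Since $|\nabla^2u|\geq|\nabla k|$, this proves \eqref{boch} and the pointwise inequalities.

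For \eqref{second}, take $\phi=\chi^{n+2}$ with a cut-off function $\chi$. By H\"older's and Sobolev's inequalities,
\[\int\phi|du|^2G^2\leq C\|du\|^2_{L^n(B_{2R})}\|\nabla(\sqrt\phi\,G)\|_2^2,\qquad
\|\chi^{n/2}G\|_2\leq C\|\nabla(\sqrt\phi\,G)\|_2^{\frac n{n+2}}\|G\|_{L^1(B_{2R})}^{\frac2{n+2}}.\]
Young's inequality now allows us to absorb the error terms in \eqref{boch}.
\end{proof}

Write $E^0$ for the energy of maps defined on the round sphere. M\"obius maps are always taken to have degree one. Guerra, Lamy and Zemas \cite[Theorem 1.1]{GLZ} proved that every $u\in W^{1,n}(S^n,S^n)$ of degree one satisfies
\begin{equation}\label{GLZ}
\inf_{U\text{ M\"obius}}\int_{S^n}|du-dU|^n\leq C\,(E^0(u)-E_*).
\end{equation}
We also need a version for the first variation. In the next lemma the domain is the unit sphere, $x$ denotes its identity map, and $n\geq4$.

\begin{lem}\label{stab}
There is $\delta_0>0$ with the following property. Let $v\in W^{1,n}(S^n,S^n)$ and $h=v-x$. Suppose that $\|h\|_{W^{1,n}}\leq\delta_0$ and that $h$ is $L^2$-orthogonal to the conformal Killing fields. Put
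\[\cN(v)=\int_{S^n}\big(|h|^2+|dh|^2+|dh|^n\big).\]
Then there is $A\in W^{1,n}(S^n,\Lambda^2\R^{n+1})$ such that
\[\int|dv|^{n-2}\langle v\wedge dv,dA\rangle\geq c\,\cN(v),\qquad\int\big(|dA|^2+|dA|^n\big)\leq C\cN(v).\]
If $v$ is equivariant under a subgroup of $O(n+1)$, so is $A$.
\end{lem}

\begin{proof}
Take the Hodge decomposition $h\wedge dh=dA'+Z$, where $A'$ has mean zero and $Z=\Pi(h\wedge dh)$ is coexact. The projection $\Pi$ is a singular integral operator and $\Pi\,dh=0$, so $Z$ is a commutator. The theorem of Coifman, Rochberg and Weiss \cite{CRW} gives
\begin{equation}\label{crw}
\|Z\|_p\leq C\|h\|_{BMO}\|dh\|_p\leq C\|dh\|_n\|dh\|_p,\qquad p=2,n.
\end{equation}
Set $A=x\wedge h+A'$, $\omega=v\wedge dv$, $\omega_0=x\wedge dx$ and $\gamma=\omega-\omega_0$. Then
\[\gamma=v\wedge dh+h\wedge dx,\qquad dA=\gamma-2h\wedge dx-Z.\]
Since $v\cdot dh=-h\cdot dx$, we have $\big||\gamma|-|dh|\big|\leq C|h|$. The upper bound for $dA$ follows, and equivariance is clear from the construction.

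Let $b=|\omega|^{n-2}\omega-|\omega_0|^{n-2}\omega_0$ and $\cN=\cN(v)$. As $|\omega|=|dv|$ and $|\omega_0|^{n-2}\omega_0$ is divergence free, the integral to be bounded below equals
\begin{equation}\label{three}
\int\langle b,\gamma\rangle-2\int\langle b,h\wedge dx\rangle-\int\langle b,Z\rangle.
\end{equation}
Let $\cL$ be the derivative of $\omega\mapsto|\omega|^{n-2}\omega$ at $\omega_0$. We have
\[\langle b,\gamma\rangle\geq c(|\gamma|^2+|\gamma|^n),\qquad|b-\cL\gamma|\leq C(|\gamma|^2+|\gamma|^{n-1}).\]

Suppose that \eqref{three} is at most $o(\cN)$ along a sequence with $0\neq h\to0$ in $W^{1,n}$. By \eqref{crw}, the last integral is $o(\cN)$. Pass to a subsequence along which $h,\gamma\to0$ almost everywhere and $h/\sqrt\cN\to X$ weakly in $W^{1,2}$ and strongly in $L^2$. Since $|h|\leq2$, we get $\int|h|^p=o(\cN)$ for all $p>2$. The field $X$ is tangent, because $x\cdot h=-|h|^2/2$, and it is orthogonal to the conformal Killing fields. Also $\gamma/\sqrt\cN\rightharpoonup\gamma_\infty=x\wedge dX+X\wedge dx$ in $L^2$. H\"older's inequality now gives
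\[\cN^{-1}\int\langle b,h\wedge dx\rangle\to\int\langle\cL\gamma_\infty,X\wedge dx\rangle.\]
Moreover $\langle b,\gamma\rangle=\langle\cL'\gamma,\gamma\rangle$, where the nonnegative symmetric matrices $\cL'$ tend to $\cL$ almost everywhere. By Egorov's theorem and weak lower semicontinuity,
\begin{align*}
0\geq\int\langle\cL\gamma_\infty,\gamma_\infty-2X\wedge dx\rangle
&=n^{\frac n2-1}\int\Big(|\nabla X|^2-(n-1)|X|^2+\frac{n-2}n(\dv X)^2\Big)\\
&=2n^{\frac n2-1}\int\Big|\mathrm{sym}\nabla X-\frac{\dv X}n\id\Big|^2.
\end{align*}
So $X$ is conformal Killing, and hence $X=0$. Then $\int|h|^2$ and the middle term of \eqref{three} are $o(\cN)$, while the first term is at least $c\cN$. This is a contradiction.
\end{proof}

\section{Construction of the metric}

Let $n\geq37$. Multiplying the domain metric by a constant only rescales time. We may therefore take $S^n=\R^n\cup\{\infty\}$ with the round metric $g_0=(1+|x|^2)^{-2}dx^2$ of radius $1/2$. Write
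\[x=(y,x'),\qquad y\in\R^2,\qquad x'=(z,\zeta)\in\C^2\times\R^{n-6}.\]
We choose the coordinates so that $S^2=\{x'=0\}\cup\{\infty\}$ and $\Gamma$ is the boundary of a bounded domain $\Omega\subset\R^2$. We identify $y$ with $(y,0)$, and we denote Euclidean gradients by $\p$.

\subsection{A spiral potential}

\begin{lem}\label{spiral}
There is $w\in C^\infty(\R^2)$, positive in $\Omega$ and zero elsewhere, with the following properties.

\textbf{(a)} Fix $\beta>0$. As $\mu=w(a)\to0$ with $a\in\Omega$, we have $|\p w(a)|=\mu^{1+o(1)}$. Uniformly for $|y-a|\leq\mu^\beta$,
\[w(y)=(1+o(1))\mu,\qquad\p w(y)=\p w(a)+o(|\p w(a)|).\]

\textbf{(b)} Let $a:[0,T)\to\Omega$ be continuous. Suppose that $w(a(t))\to0$ as $t\nearrow T$, and that $w(a(t'))\leq2w(a(t))$ whenever $t\leq t'$. Then the set of limit points of $a$ is $\Gamma$.
\end{lem}

\begin{proof}
Let $\Phi$ be a Riemann map from $\Omega$ to the unit disc. By Carath\'eodory's theorem it extends to a homeomorphism of the closures. Put $q=(1-|\Phi|)^{-1}$ and $\theta=\arg\Phi$. Let $w=e^{-\ell}$ in $\Omega$, where $\ell\in C^\infty(\Omega)$ and
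\[\ell=q+6\sin(q-\theta)\qquad\text{for }q\geq2.\]
The estimates of Koebe and Cauchy give $c/q\leq|\Phi'|\leq Cq$ and $\mathrm{dist}(\cdot,\Gamma)\geq cq^{-2}$. So each derivative of $\ell$ is bounded by a constant times a power of $q$. Since $(\p_q+\p_\theta)\ell=1$, we also have $|\p\ell|\geq c/q$ for $q\geq2$. As $q=|\log w|+O(1)$, the extension of $w$ by zero is smooth and (a) holds.

In (b), all limit points lie on $\Gamma$. It suffices to show that the path meets each ray $\{\theta=\theta_0\}$ at times arbitrarily close to $T$. If not, we can choose $\theta(t)\in(\theta_0,\theta_0+2\pi)$ continuously for $t$ near $T$, and $q-\theta\to\infty$. For a large integer $k$, the function $q-\theta$ takes the value $2\pi k+\pi/2$ and later the value $2\pi k+3\pi/2$. Between these times $\ell$ decreases by at least $12-3\pi>\log2$. This contradicts the hypothesis.
\end{proof}

\subsection{The metric and its symmetries}

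Consider the symmetric matrix
\[L(z)=z\otimes z+3\,(iz)\otimes(iz)-|z|^2\id\]
on $\C^2=\R^4$, extended by zero to $\R^n$. Let $\chi_0\in C_c^\infty(\R^n)$ be radial and equal to $1$ near $\overline\Omega$. For $\eta>0$ define
\begin{equation}\label{metric}
g=(1+|x|^2)^{-2}\exp\big(\eta\chi_0(x)\,(w(y)^2-|x'|^2)\,L(z)\big).
\end{equation}
This is a smooth metric on $S^n$, and $g\to g_0$ in $C^\infty$ as $\eta\to0$. We fix $\eta$ so that $g$ lies in the prescribed neighborhood.

Put $\psi=\eta\chi_0|z|^2(w^2-|x'|^2)$ and $\vt=iz/|z|$. Relative to $g_0$, the metric $g$ has the eigenvalue $e^{2\psi}$ in the direction $\vt$. It has the eigenvalue $e^{-\psi}$ on the orthogonal complement of $\C z$ in $\C^2$, and the eigenvalue $1$ in the remaining directions. In particular, $g$ and $g_0$ have the same volume element.

Let $\cG$ be the group generated by $U(2)$ and complex conjugation acting on $z$, and by $O(n-6)$ acting on $\zeta$. It acts isometrically on $(S^n,g)$ and on the target $S^n\subset\R^3\times\C^2\times\R^{n-6}$. \emph{Equivariant} will mean $\cG$-equivariant. By uniqueness, the flow preserves equivariance.

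If $z\neq0$, the vectors in $\C^2$ fixed by the stabilizer of $z$ are the real multiples of $z$. So an equivariant map into $\R^{n+1}$ has the form $\xi=(\xi_0,\xi_1z,\xi_2)$, where the $\xi_i$ are $U(2)$-invariant and $\xi_1$ is real. Its derivative along a vector $X$ tangent to a $U(2)$-orbit is $(0,\xi_1X,0)$. For equivariant $u$ and $\xi$ it follows that
\begin{equation}\label{reduce}
(1+|x|^2)^{-2}\langle du,d\xi\rangle_g=\p u\cdot\p\xi+W\,\p_\vt u\cdot\p_\vt\xi,
\end{equation}
where
\[0\leq W=e^{-2\psi}+2e^\psi-3=3\psi^2+O(\psi^3).\]
Hence the energy of an equivariant map is
\begin{equation}\label{redE}
E(u)=\frac1n\int_{\R^n}\big(|\p u|^2+W|\p_\vt u|^2\big)^{n/2}dx\geq E^0(u).
\end{equation}

An invariant function has the same gradient and Laplacian for $g$ as for $g_0$. We shall use this for $\rho=|x'|/(1+|x|^2)$, which is comparable to the distance from $S^2$ and satisfies
\begin{equation}\label{rho}
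|\nabla\rho|^2=1-4\rho^2,\qquad\Delta(\rho^2/2)=n-2-4(n+1)\rho^2.
\end{equation}

\subsection{The energy of a bubble}

Let $\pi$ be an equivariant inverse stereographic projection onto the target, and orient the domain so that $\pi$ has degree one. Each M\"obius map has the form $U=O\,\pi((x-a)/\lambda)$ with $O\in SO(n+1)$, and
\[|\p U|=\frac{2\sqrt n\,\lambda}{\lambda^2+|x-a|^2},\qquad|\p_\vt U|^2=\frac1n|\p U|^2.\]
We call $(a,\lambda)$ its parameters. If $U$ is equivariant, then $a\in\R^2$.

Replacing $w$ by a constant $\mu$ in the leading term of $E(U)-E_*$ gives
\begin{equation}\label{F}
\frac{3\eta^2}{2n}\int_{\R^n}|z|^4(\mu^2-|x'|^2)^2|\p U|^n\,dx=\mu^8F(\lambda/\mu).
\end{equation}
Integrating first in $y$ and then over spheres in $x'$, we find
\[F(s)=c\,(M_2s^4-2M_3s^6+M_4s^8),\qquad M_k=\int_0^\infty\frac{t^{k+n/2-2}}{(1+t)^{n-1}}\,dt,\]
with $c>0$. These beta integrals satisfy $M_3/M_2=\frac{n+2}{n-6}$ and $M_4/M_3=\frac{n+4}{n-8}$. The derivative
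\[F'(s)=4cs^3(M_2-3M_3s^2+2M_4s^4)\]
has two simple positive zeros if $9M_3^2>8M_2M_4$. This condition reads $n^2-38n+48>0$, which holds for $n\geq37$.

The larger zero $s_0$ is a strict local minimum of $F$, and $F_0=F(s_0)$ is positive by \eqref{F}. Fix a small interval $J=[s_-,s_+]$ around $s_0$, and then $\delta\in(0,1/5)$, so that
\begin{equation}\label{well}
\begin{gathered}
F\geq F_0\ \text{ and }\ 8F-sF'>0\ \text{ on }J,\qquad F'\neq0\ \text{ on }J\setminus\{s_0\},\\
F(s_\pm)\geq(1+5\delta)F_0.
\end{gathered}
\end{equation}

\begin{lem}\label{param}
Let $u$ be an equivariant $W^{1,n}$ map of degree one with $E^0(u)-E_*$ small. There is an equivariant M\"obius map $U[u]$, depending continuously on $u$, such that $v=u\circ U[u]^{-1}$ satisfies the hypotheses of Lemma \ref{stab}. Moreover $\|v-\id\|_{W^{1,n}}\to0$ as $E^0(u)\to E_*$.
\end{lem}

\begin{proof}
By \eqref{GLZ} and conformal invariance, there is a M\"obius map $U_1$ such that the differential of $v_1=u\circ U_1^{-1}$ is close to that of the identity in $L^n$. Poincar\'e's inequality and $|v_1|=1$ show that $v_1$ is close to the identity in $W^{1,n}$.

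For a M\"obius transformation $\Psi$ of the unit sphere, project $v_1\circ\Psi$ onto the conformal Killing fields. A change of variables shows that this function of $\Psi$ is locally $C^1$-close to the one for $v_1=\id$. The latter vanishes at $\Psi=\id$ and has invertible differential there. So there is a unique zero $\Psi$ in a fixed neighborhood of the identity. It depends continuously on $v_1$ and tends to the identity with $v_1$. Put $U[u]=\Psi^{-1}\circ U_1$.

Two M\"obius maps whose differentials are close in $L^n$ differ by a transformation close to the identity. Hence $U[u]$ does not depend on $U_1$. For the same reason it equals its conjugates under $\cG$.
\end{proof}

We call the parameters of $U[u]$ the parameters of $u$.

\section{A weighted energy near the bubble}

Let $\mu_0>0$ be small. In the rest of the paper the constants $c,C>0$ do not depend on $\mu_0$, and $o(1)$ denotes a quantity that tends to zero uniformly as $\mu_0\to0$. All statements are for sufficiently small $\mu_0$.

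\begin{definition}
An equivariant $C^1$ map $u$ of degree one with parameters $(a,\lambda)$ is \emph{admissible} if
\[E(u)\leq E_*+2F_0\mu_0^8,\qquad0<\mu:=w(a)\leq2\mu_0,\qquad s:=\lambda/\mu\in J.\]
\end{definition}

We shall localize at a radius $\mu^\kappa$. Given $\kappa$, define $\kappa_1$ and $\sigma$ by
\begin{equation}\label{k1}
n(1-\kappa_1)=8+\frac{n-2}{n-1}\kappa,\qquad\sigma=\kappa_1+8-n+\frac n2(\kappa+\kappa_1).
\end{equation}
Let $\kappa_*=\frac{n-8}{n+1}$, so that $n(1-\kappa_*)=8+\kappa_*$ and $\kappa_*>8/11$. At $\kappa=\kappa_*$ we have $\kappa_1>\kappa_*$ and $\sigma=(1+\frac n2)(\kappa_1-\kappa_*)>0$. We fix $\kappa<\kappa_*$ so close to $\kappa_*$ that
\begin{equation}\label{kappa}
n(1-\kappa)>8+\kappa,\qquad\frac8{11}<\kappa<\kappa_1<1,\qquad\sigma>0.
\end{equation}

For $r>0$ define
\[\rho_r=\max(\rho,r),\qquad\phi_r=(r/\rho_r)^{11},\qquad\cE_r(u)=\int_{S^n}\phi_r\,e(u)\,dv-E_*.\]
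Note that $\phi_r$ and $\cE_r$ are nondecreasing in $r$. In this section $u$ is admissible and
\begin{equation}\label{range}
(\mu/2)^\kappa\leq r\leq\mu_0^\kappa.
\end{equation}
Balls are Euclidean and $B_R=B_R(a)$. We have $\phi_r=1$ on $B_r(y)$ for each $y\in\Omega$. Whenever $\tau$ is involved we assume $V\in W^{1,2}$, and we put
\begin{gather*}
D_r=\int_{S^n}\phi_r|\tau|^2dv,\qquad H_r=\int_{S^n\setminus B_{r/4}}\phi_r\frac{G^2}{\rho_r^2}\,dv,\\
\Lambda_r=D_r+H_r,\qquad\alpha=\alpha_r=(r^n\Lambda_r)^{\frac1{2n-2}}.
\end{gather*}
The number $\alpha$ measures the deviation of $u$ from a bubble at the scale $r$. By H\"older's inequality,
\begin{equation}\label{ann}
\int_{B_r(y)\setminus B_{r/4}}|\p u|^n\,dx\leq C\alpha^n\qquad\text{for all }y\in\Omega.
\end{equation}
Put $m(x)=\mu+|x-a|$. Since $w$ is Lipschitz and $n>16$, every M\"obius map $U$ with parameters $(a,\lambda)+o(\mu)$ satisfies
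\begin{equation}\label{moments}
W\leq Cm^8,\qquad\int_{\R^n}m^k|\p U|^n\,dx\leq C\mu^k\quad(0\leq k\leq16).
\end{equation}

\subsection{Truncation and Pohozaev identities}

Let $r'=2^{-j}r$ with $j\geq1$ bounded. The energy of $u$ outside $B_{r'}$ is $o(1)$. Choose $r''\in(r',3r'/2)$ with
\[r'\int_{\p B_{r''}}|\p u|^n\leq C\int_{B_{2r'}\setminus B_{r'}}|\p u|^n.\]
By Morrey's inequality, the oscillation of $u$ on $\p B_{r''}$ is $o(1)$. On $B_{2r'}\setminus B_{r''}$, interpolate linearly between these boundary values and their mean, and project to $S^n$.

This gives an equivariant Lipschitz map, the \emph{truncation} of $u$ at $r'$. It equals $u$ on $B_{r'}$ and is constant outside $B_{2r'}$. Its energy on $B_{2r'}\setminus B_{r'}$ is at most $C$ times that of $u$. Its gradient differs from $\p u$ by $o(1)$ in $L^n$. So it has degree one, and its parameters are $(a,\lambda)+o(\mu)$.

\begin{lem}\label{lower}
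We have $\displaystyle\cE_r(u)\geq\int_{B_r}e(u)\,dv-E_*\geq(F(s)-o(1))\mu^8>0$.
\end{lem}

\begin{proof}
Fix a large integer $k$, and let $X$ be the energy of $u$ on $B_r\setminus B_{2^{-k}r}$. One of the $k$ dyadic annuli $B_{2r'}\setminus B_{r'}$ in this region carries energy at most $X/k$. Let $u'$ be the truncation at $r'$, and put
\[Z=E(u')-E_*+\int_{B_r\setminus B_{r'}}e(u)\,dv.\]
Applying \eqref{GLZ} to $u'$ bounds the energy on $B_{r'}\setminus B_{2^{-k}r}$ and gives $X\leq CZ+C_k(\mu/r)^n$. Here $C$ is independent of $k$, and $(\mu/r)^n=o(\mu^8)$ by \eqref{kappa}. Therefore
\[\int_{B_r}e(u)\,dv-E_*\geq Z-CX/k\geq(1-C/k)Z-o(\mu^8).\]
By \eqref{redE} and convexity,
\[Z\geq E(u')-E^0(u')\geq\frac12\int W|\p_\vt u'|^2|\p u'|^{n-2}dx.\]
Now $\mu^{-8}W(a+\mu x)\to3\eta^2|z|^4(1-|x'|^2)^2$ locally uniformly, and $\|\p(u'-U[u])\|_n=o(1)$. By \eqref{F}, the last expression is at least $(F(s)-o(1))\mu^8$. Since $k$ is arbitrary, the lemma follows.
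\end{proof}

Let $\tilde u$ be the truncation at $r/2$. Put $\tilde U=U[\tilde u]$ and $\cN=\cN(\tilde u\circ\tilde U^{-1})$. By conformal invariance, and because $\tilde u$ is constant outside $B_r$,
\begin{equation}\label{Nbound}
(\mu/r)^n+\int_{\R^n}\big(|\p\tilde U|^{n-2}|\p(\tilde u-\tilde U)|^2+|\p(\tilde u-\tilde U)|^n\big)dx\leq C\cN.
\end{equation}
In the notation of Lemma \ref{stab}, we have $\int\langle dx,dh\rangle=-\frac n2\int|h|^2$. Taylor's formula therefore gives
\begin{equation}\label{upper}
E^0(\tilde u)\leq E_*+C\cN.
\end{equation}

\begin{lem}\label{close}
We have $\cN\leq C(\alpha^n+\mu^{16})$.
\end{lem}

\begin{proof}
Pull back by $\tilde U$ the map given by Lemma \ref{stab}, and subtract its mean over $B_r$. We obtain an equivariant $A$ with
\[c\cN\leq\int_{B_r}|\p\tilde u|^{n-2}\langle\tilde u\wedge\p\tilde u,\p A\rangle dx,\qquad\int_{\R^n}\big(|\p\tilde U|^{n-2}|\p A|^2+|\p A|^n\big)dx\leq C\cN.\]
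Let $\chi$ be a cut-off function, radial about $a$, which equals $1$ on $B_{r/4}$ and is supported in $B_{r/2}$. Test the second equation in \eqref{cons} with $\chi A$.

Define $\xi$ by $\xi\cdot p=\langle\chi A,u\wedge p\rangle$ for $p\in\R^{n+1}$. The tensors $\p_iu\cdot\p_j\xi$ and $\langle u\wedge\p_iu,\p_j(\chi A)\rangle$ have the same symmetric part, so \eqref{reduce} applies. Thus replacing $g$ by the Euclidean metric changes the integrand by at most $CW|\p u|^{n-1}|\p(\chi A)|$.

By \eqref{ann} and Poincar\'e's inequality, all integrals over $B_r\setminus B_{r/4}$ are bounded by $C\alpha^{n-1}\cN^{1/n}$. So is the tension term, since $\|A\|_{L^2(B_r)}\leq Cr^{n/2}\cN^{1/n}$. Using \eqref{moments} and \eqref{Nbound}, we get
\begin{align*}
\cN&\leq C\alpha^{n-1}\cN^{1/n}+C\int_{B_r}W\big(|\p\tilde U|^{n-1}+|\p(\tilde u-\tilde U)|^{n-1}\big)|\p A|\,dx\\
&\leq C\alpha^{n-1}\cN^{1/n}+C\mu^8\cN^{1/2}+Cr^8\cN.
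\end{align*}
Young's inequality completes the proof.
\end{proof}

The next lemma says that the bubble always feels a force along $S^2$, and that its scale is near equilibrium when $\alpha$ is small.

\begin{lem}\label{poho}
Suppose also that $r\leq(2\mu)^\kappa$. Then
\begin{equation}\label{force}
\alpha^n\geq\mu^{8+\kappa+o(1)}.
\end{equation}
If $\alpha^n=o(\mu^8)$, then $s=s_0+o(1)$ and
\begin{equation}\label{core}
\int_{B_{r/2}}e(u)\,dv\leq E_*+(F_0+o(1))\mu^8.
\end{equation}
\end{lem}

\begin{proof}
We may assume $\alpha^n\leq\mu^8$, so that $\cN\leq C\mu^8$. Put
\[Q=\tfrac12|\p_\vt\tilde u|^2\big(|\p\tilde u|^2+W|\p_\vt\tilde u|^2\big)^{\frac{n-2}2}.\]
If $|f|\leq Cm^8$ on $B_r$, then \eqref{moments} and \eqref{Nbound} give
\begin{equation}\label{eval}
\Big|\int_{B_r}f\,\Big(Q-\frac1{2n}|\p\tilde U|^n\Big)dx\Big|\leq C(\mu^8\cN^{1/2}+r^8\cN+\mu^{16})=o(\mu^8).
\end{equation}

Let $\chi$ be as in the preceding proof. Let $Y$ be either the constant field $\nu=\p w(a)/|\p w(a)|\in\R^2$ or the field $x-a$. We vary $u$ by the flow of $\chi Y$, which commutes with $\cG$. The derivative of the energy is $-\int\tau\cdot du(\chi Y)\,dv$. Indeed, the stress-energy tensor $V\cdot du-e(u)g$ is a $C^1$ function of $V\in W^{1,2}\cap L^\infty$, and its divergence is $\tau\cdot du$.

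On $B_{r/4}$ the field generates similarities that preserve the direction $\vt$. By a change of variables in \eqref{redE}, the same derivative equals
\[-\int\chi\,(Y\cdot\p W)\,Q\,dx+O\Big(r^{-1}\sup_{B_r}|Y|\int_{B_r\setminus B_{r/4}}|\p u|^ndx\Big).\]
By \eqref{Nbound}, $\|\p u\|_{L^2(B_{r/2})}\leq Cr^{n/2-1}\cN^{1/n}$. With \eqref{ann} and Lemma \ref{close}, we conclude that
\begin{equation}\label{poh}
\Big|\int\chi\,(Y\cdot\p W)\,Q\,dx\Big|\leq Cr^{-1}\sup_{B_r}|Y|\,(\alpha^n+\mu^{16}).
\end{equation}

We evaluate the left side by \eqref{eval}, Lemma \ref{spiral}(a) and dominated convergence in the variable $(x-a)/\mu$. For $Y=\nu$, take $f=\mu|\p w(a)|^{-1}\chi\,\nu\cdot\p W$. The leading term of $\int fQ$ is obtained by applying $\mu\p_\mu$ to \eqref{F}. Hence
\[\mu^7|\p w(a)|\,\big(8F(s)-sF'(s)+o(1)\big)\leq Cr^{-1}(\alpha^n+\mu^{16}).\]
By \eqref{well} and Lemma \ref{spiral}(a), this proves \eqref{force}.

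For $Y=x-a$, take $f=\chi\,Y\cdot\p W$. The derivatives in $y$ contribute $o(\mu^8)$, because $r|\p w(a)|=o(\mu)$. The leading term of the rest is obtained by applying $\lambda\p_\lambda$ to \eqref{F}. Hence
\[\mu^8|sF'(s)|\leq C\alpha^n+o(\mu^8).\]
If $\alpha^n=o(\mu^8)$, then $s=s_0+o(1)$ by \eqref{well}. Finally, convexity gives $E(\tilde u)\leq E^0(\tilde u)+\int WQ\,dx$. So \eqref{core} follows from \eqref{upper}, Lemma \ref{close}, and \eqref{eval} with $f=W$.
\end{proof}

\subsection{Monotonicity}

By \eqref{enid}, along the flow $\cE_r$ decreases at the rate
\[\cQ_r=\int_{S^n}\big(\phi_r|\tau|^2+\tau\cdot V(\nabla\phi_r)\big)dv.\]

\begin{lem}\label{mono}
For every $r$ in the range \eqref{range}, we have $\cQ_r\geq c\Lambda_r$ and $D_r\geq c\Lambda_r\geq1$.
\end{lem}

\begin{proof}
We first prove the lemma under the assumptions
\begin{equation}\label{assume}
\alpha_r^n\geq\mu^{8+\kappa+o(1)},\qquad1/\Lambda_r=o(1).
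\end{equation}
We omit the subscript $r$ on $\alpha,\Lambda,D,H,\cQ$ and $\phi$. By \eqref{kappa} and Lemma \ref{close}, we have $(\mu/r)^n=o(\alpha^n)$ and $\cN\leq C\alpha^n$.

\smallskip
\emph{Step 1. There is $r_1\in[\sqrt{\mu r},r/8]$ such that}
\[\Theta:=r_1^{-2}\int_{B_{2r_1}\setminus B_{r_1}}G^2\,dv=o(\Lambda).\]
Otherwise there are $\eps>0$ and a sequence with $\mu_0\to0$ along which $\Theta\geq\eps\Lambda$ for all such $r_1$. Consider the maps $v(x)=u(a+rx)/\alpha$ on $B=B_{1/2}(0)$, modulo additive constants. Along a subsequence, the rescaled metrics converge smoothly to a constant multiple of the Euclidean metric. By \eqref{Nbound}, for each fixed $t>0$,
\[\int_{B\setminus B_t(0)}|\p v|^n\leq C+o(1),\]
with $C$ independent of $t$. In the rescaled metrics,
\[\dv(|dv|^{n-2}dv)=r^n\alpha^{1-n}\tau-\alpha|dv|^nu.\]
The first term on the right is bounded in $L^2(B)$ by the definition of $\alpha$. The second tends to zero in $L^1(B\setminus B_t(0))$. Indeed, its norm is at most $C\|\p u\|_{L^n(\R^n\setminus B_{tr})}=o(1)$.

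By \eqref{second}, the fields $|dv|^{n-2}dv$ are bounded in $W^{1,2}_{loc}(B\setminus\{0\})$. A subsequence converges strongly in $L^2_{loc}(B\setminus\{0\})$ to a field $V_\infty=|dv_\infty|^{n-2}dv_\infty$. Here $v_\infty\in W^{1,n}(B)$, and $\dv V_\infty=f$ away from the origin for some $f\in L^2(B)$. A point has zero $n$-capacity, so the equation holds in $B$.

By the theorem of Cianchi and Maz'ya \cite{CM}, a $W^{1,n}$ solution of the Euclidean $n$-Laplace system with right side in $L^2$ satisfies $V_\infty\in W^{1,2}_{loc}(B)$. Hardy's inequality then gives $V_\infty/|x|\in L^2_{loc}(B)$. But our assumption implies
\[t^{-2}\int_{t<|x|<2t}|V_\infty|^2\geq c\eps\qquad\text{for all }t\leq1/8,\]
which is a contradiction.

\smallskip
\emph{Step 2. A weighted Hardy inequality.} Let $\chi$ vanish on $B_{r_1}$ and equal $1$ outside $B_{2r_1}$, with $0\leq\chi\leq1$ and $|\nabla\chi|\leq C/r_1$. Consider the Lipschitz field $\Psi=\phi\rho_r^{-2}\rho\nabla\rho$. By \eqref{rho},
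\[\dv\Psi=O(\phi)+\frac\phi{\rho_r^2}\begin{cases}n-2,&\rho<r,\\ n-15,&\rho>r.\end{cases}\]
Apply \eqref{boch} with the weight $\phi\chi^2$, use \eqref{kato}, and add $\int\dv(\chi^2G^2\Psi)\,dv=0$. Since $\chi=1$ wherever $\phi\neq1$, we obtain
\begin{equation}\label{hardy}
\cQ\geq\int\phi\chi^2\big(\mathcal B-|du|^2G^2-CG^2\big)dv-C\int|\nabla\chi|\,G\Big(|\tau|+\chi|\nabla G|+\frac Gr\Big)dv.
\end{equation}
To describe $\mathcal B$, put $\xi=G\rho_r^{-2}\rho\nabla\rho$, so that $|\xi|\leq G/\rho_r$. On $\{\rho<r\}$,
\[\mathcal B=\frac{2n-3}{(n-1)^2}|\nabla G|^2+2\langle\nabla G,\xi\rangle+(n-2)\frac{G^2}{r^2}.\]
On $\{\rho>r\}$,
\begin{align*}
\mathcal B={}&\Big\langle\frac{2n-3+(n-2)^2P}{(n-1)^2}\nabla G,\nabla G\Big\rangle\\
&+\Big\langle\Big(2-11\,\frac{1+(n-2)P}{n-1}\Big)\nabla G,\xi\Big\rangle+(n-15)\frac{G^2}{\rho^2}.
\end{align*}

We claim that $\mathcal B\geq c(|\nabla G|^2+G^2/\rho_r^2)$. On $\{\rho<r\}$ this follows from $(2n-3)(n-2)>(n-1)^2$. On $\{\rho>r\}$ we diagonalize $P$. It suffices to check that
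\[\Big(2-11\,\frac{1+(n-2)p}{n-1}\Big)^2<4(n-15)\frac{2n-3+(n-2)^2p}{(n-1)^2}\qquad(0\leq p\leq1).\]
The left side is convex in $p$ and the right side is affine, so only the endpoints matter. At $p=1$ the inequality reads $81<4(n-15)$. At $p=0$ it reads $(2n-13)^2<4(n-15)(2n-3)$. Both hold for $n\geq37$.

Put $I=\int\phi\chi^2(|\nabla G|^2+G^2/\rho_r^2)\,dv$, so that $I\geq H$. The energy of $u$ outside $B_{r_1}$ is $o(1)$. By Sobolev's inequality,
\[\int\phi\chi^2|du|^2G^2dv\leq o(1)\|\sqrt\phi\,\chi G\|^2_{W^{1,2}}\leq o(1)(I+\Theta).\]
Next, $\int\phi\chi^2G^2dv\leq\eps I+C_\eps$ for each fixed $\eps>0$. This is clear on $\{\rho\leq\rho_0\}$ if $\rho_0$ is small. On $\{\rho>\rho_0\}$ we have $\chi=1$, and $\phi$ is comparable to the constant $r^{11}\leq1$. There we interpolate $L^2$ between $W^{1,2}$ and $L^1$, and use $\|G\|_1\leq C$.

The last integral in \eqref{hardy} is at most $C\sqrt\Theta(\sqrt D+\sqrt I)+C\Theta$. By Step 1 and \eqref{assume}, we conclude that
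\[\cQ\geq cH-o(\Lambda).\]
We also have $|\cQ-D|\leq11\sqrt{DH}$, so $\cQ\geq D/2-CH$. Together these give $\cQ\geq c\Lambda$. Then $c\Lambda\leq D+11\sqrt{D\Lambda}$ gives $D\geq c\Lambda$, with a smaller $c$.

\smallskip
\emph{Step 3. Verification of \eqref{assume}.} Let $r_0=(\mu/2)^\kappa$. By \eqref{force}, the first condition holds at $r_0$. So does the second, since $\Lambda_{r_0}\geq c\mu^{18-n\kappa}$ and $n\kappa>18$. Hence the lemma holds at $r_0$. For $r\geq r_0$ it follows that $\Lambda_r\geq D_r\geq D_{r_0}\geq c\Lambda_{r_0}$. This gives \eqref{assume} for every $r$ in \eqref{range}.
\end{proof}

\subsection{Relaxation}

If the weighted energy lies above the bottom of the well, then \eqref{force} improves by a power of $\mu$.

\begin{lem}\label{relax}
Suppose that $r\leq(2\mu)^\kappa$, that $\cE_r(u)\geq(1+\delta)F_0\mu^8$, and that $\cE_R(u)\leq2F_0R^{8/\kappa}$ for all $R\geq r$. Then $\alpha\geq c\mu^{1-\kappa_1}$.
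\end{lem}

\begin{proof}
Let $K>1$. By Lemma \ref{lower}, the set $\{\rho\leq Kr\}$ carries energy at least $E_*$. Hence
\[\int_{\rho>Kr}\phi_r\,e(u)\,dv\leq K^{-11}\cE_{Kr}(u)\leq CK^{8/\kappa-11}\mu^8.\]
Since $\kappa>8/11$, we can fix $K$ so that this is at most $\delta F_0\mu^8/2$.

The set $\{\rho\leq Kr\}$ has volume at most $Cr^{n-2}$. By H\"older's inequality,
\[\int_{\{\rho\leq Kr\}\setminus B_{r/2}}e(u)\,dv\leq C(r^2H_r)^{\frac n{2n-2}}\,r^{\frac{(n-2)^2}{2n-2}}\leq C\alpha^nr^{-\frac{n-2}{n-1}}.\]
Suppose that $\alpha=o(\mu^{1-\kappa_1})$ along a sequence with $\mu_0\to0$. By \eqref{k1}, the last expression is $o(\mu^8)$. Moreover \eqref{core} applies. Adding the three contributions gives $\cE_r(u)\leq(1+\delta/2+o(1))F_0\mu^8$, contrary to the hypothesis.
\end{proof}

\section{Finite-time blow-up along a Jordan curve}

\subsection{The displacement of the bubble}

A moving bubble has to carry its tail with it, and this costs length in $L^2$. We use this to show that the center hardly moves while the conclusion of Lemma \ref{relax} holds. Along a solution, we write $a(t)$, $\lambda(t)$, $\mu(t)$ and so on for the quantities associated with $u(t)$.

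\begin{lem}\label{move}
Let $\bar\mu\leq\mu_0$ and $r=\bar\mu^\kappa$. Let $u$ be a regular solution that is admissible on a compact time interval $I$, with $\bar\mu/2\leq\mu(t)\leq2\bar\mu$. Suppose that
\[\alpha_r(t)\geq c\bar\mu^{1-\kappa_1}\ \text{ for a.e. }t\in I,\qquad\int_I\Lambda_r\,dt\leq C\bar\mu^8.\]
Then $|a(t)-a(t')|\leq C(\bar\mu^{\kappa_1}+\bar\mu^\sigma)$ for all $t,t'\in I$.
\end{lem}

\begin{proof}
Let $\eps>0$ be small and $K$ large, to be fixed below. For $\bar\mu\leq R\leq r$, call a time $t$ \emph{$R$-good} if there is an equivariant M\"obius map $U$, with parameters within $\lambda(t)/2$ of $(a(t),\lambda(t))$, such that
\[\|\p(u(t)-U)\|_{L^n(B_R(y))}\leq\eps\bar\mu/R\qquad\text{for all }y\in\Omega.\]

\smallskip
\emph{Step 1. If $t,t'$ are $R$-good and $|a(t)-a(t')|\geq KR$, then}
\begin{equation}\label{sep}
\Big|\int_t^{t'}\sqrt{D_r}\,\Big|\geq c\bar\mu R^{n/2-1}.
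\end{equation}
Let $U,U'$ be the corresponding M\"obius maps and $B=B_R(a(t))$. The explicit form of these maps gives
\[\inf_{p\in\R^{n+1}}\|U-p\|_{L^2(B)}\geq c\bar\mu R^{n/2-1},\qquad\|\p U'\|_{L^n(B)}\leq CK^{-2}\bar\mu/R.\]
By Poincar\'e's inequality,
\[\inf_p\|u(t)-u(t')-U-p\|_{L^2(B)}\leq C(\eps+K^{-2})\bar\mu R^{n/2-1}.\]
We can therefore fix $\eps$ and $K$ so that $\|u(t)-u(t')\|_{L^2(B)}\geq c\bar\mu R^{n/2-1}$. Since $\p_tu=\tau$ and $\phi_r=1$ on $B$, this proves \eqref{sep}.

\smallskip
\emph{Step 2. Two criteria for good times.} If $R\leq3\bar\mu$, every time is $R$-good, with $U=U[u(t)]$. For general $R\leq r$, the estimates \eqref{ann}, \eqref{Nbound}, \eqref{force} and Lemma \ref{close} give
\[\|\p(u-\tilde U)\|_{L^n(B_R(y))}\leq C\alpha_r.\]
So there is $c_1>0$ such that almost every $t$ with $\alpha_r(t)\leq c_1\bar\mu/R$ is $R$-good.

\smallskip
\emph{Step 3. The cost of a crossing.} Fix a unit vector $\nu\in\R^2$. An \emph{$R$-crossing} is an interval $[t',t'']\subset I$ on which
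\[\nu\cdot a(t')\leq\nu\cdot a(t)\leq\nu\cdot a(t'')=\nu\cdot a(t')+KR.\]
We claim that there is $c_2>0$ with the following property. If $3\bar\mu\leq R\leq r$, and $I'$ is an $R$-crossing on which $\alpha_r\geq c_1\bar\mu/R$ almost everywhere, then
\begin{equation}\label{cost}
\int_{I'}\Lambda_r\,dt\geq c_2\,\bar\mu^n(rR)^{-n/2}.
\end{equation}

The interval $I'$ contains two $(R/3)$-crossings, which correspond to the first and the last third of the range of $\nu\cdot a$. Suppose that each contains an $(R/3)$-good time. The centers at these times are at least $KR/3$ apart, so \eqref{sep} gives
\[\int_{I'}\Lambda_r\geq r^{-n/2}(c_1\bar\mu/R)^{n-1}\int_{I'}\sqrt{D_r}\geq c_2\bar\mu^n(rR)^{-n/2}.\]
This defines $c_2$. By Step 2, this case always occurs when $R\leq9\bar\mu$.

Otherwise, one of the two smaller crossings has no $(R/3)$-good time. By Step 2, $\alpha_r\geq c_1\bar\mu/(R/3)$ almost everywhere on it. The claim for $R/3$ then gives a lower bound larger than \eqref{cost}. So the claim follows by induction over the ranges $R\leq3^k\bar\mu$.

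\smallskip
\emph{Step 4. Conclusion.} Take $R=C_1\bar\mu^{\kappa_1}$, with $C_1$ so large that $\alpha_r\geq c_1\bar\mu/R$ almost everywhere on $I$. By \eqref{kappa}, $3\bar\mu\leq R\leq r$. A displacement $d$ in the direction $\nu$ produces $\lfloor d/(KR)\rfloor$ $R$-crossings with disjoint interiors. By \eqref{cost} and \eqref{k1},
\[d\leq CR\big(1+\bar\mu^{8-n}(rR)^{n/2}\big)\leq C(\bar\mu^{\kappa_1}+\bar\mu^\sigma).\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Choose $a_0\in\Omega$ with $w(a_0)=\mu_0$, and let
\[u_0(x)=\pi\Big(\frac{x-a_0}{s_0\mu_0}\Big).\]
By \eqref{redE}, \eqref{F} and \eqref{moments},
\begin{equation}\label{init}
E(u_0)=E_*+(F_0+o(1))\mu_0^8.
\end{equation}
Let $u$ be the regular solution on its maximal interval $[0,T)$. Each $u(t)$ is equivariant, has degree one, and has energy at most $E(u_0)$. By Lemmas \ref{energy} and \ref{param}, its parameters are defined and continuous on $[0,T)$. As long as $\mu(t)=w(a(t))$ is positive, put
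\[\mu_*(t)=\min_{[0,t]}\mu,\qquad r(t)=\mu_*(t)^\kappa,\qquad\Xi(t)=\frac{\cE_{r(t)}(u(t))}{F_0\,\mu(t)^8}.\]

\smallskip
\emph{Step 1. The bubble stays in the well.} We claim that for all $t<T$,
\begin{equation}\label{trap}
s_-\mu(t)\leq\lambda(t)\leq s_+\mu(t),\qquad\mu(t)\leq2\mu_*(t),\qquad\Xi(t)\leq1+4\delta.
\end{equation}
At $t=0$ these inequalities are strict, and $\Xi(0)\leq1+o(1)$ by \eqref{init}. The first condition keeps $\mu$ positive on compact intervals. So it suffices to assume \eqref{trap} on $[0,t_1]$, with $t_1<T$, and to show that the inequalities are strict at $t_1$.

On $[0,t_1]$ the maps $u(t)$ are admissible. If $r(t)\leq R\leq r(0)$, then $R$ satisfies \eqref{range} at all times in $[t,t_1]$. By Lemmas \ref{energy} and \ref{mono},
\begin{equation}\label{decay}
\cE_R(u(t'))+c\int_t^{t'}\Lambda_R\leq\cE_R(u(t))\qquad(t\leq t'\leq t_1).
\end{equation}
Apply this starting from the first time at which $\mu^\kappa=R$. We obtain
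\begin{equation}\label{morrey}
\cE_R(u(t))\leq(1+4\delta)F_0R^{8/\kappa}\qquad\text{for all }t\leq t_1\text{ and }R\geq r(t),
\end{equation}
where for $R\geq r(0)$ we use \eqref{init} instead.

Lemma \ref{lower} and the bound on $\Xi$ give $F(s(t_1))\leq(1+4\delta+o(1))F_0$. By \eqref{well}, $s(t_1)$ is interior to $J$. Lemma \ref{lower} and \eqref{morrey} with $R=r(t_1)$ give $\mu(t_1)^8\leq(1+5\delta)\mu_*(t_1)^8$. So the first two conditions in \eqref{trap} are strict.

Suppose that $\Xi(t_1)=1+4\delta$. Let $t_0<t_1$ be the last time at which $\Xi=1+2\delta$. By \eqref{decay},
\[\cE_{r(t_1)}(u(t_1))\leq\cE_{r(t_0)}(u(t_1))\leq\cE_{r(t_0)}(u(t_0)).\]
Hence
\[\mu(t_1)\leq\gamma\mu(t_0),\qquad\text{where }\gamma=\Big(\frac{1+2\delta}{1+4\delta}\Big)^{1/8}\in(\tfrac12,1).\]
Let $t_2\leq t_1$ be the first time after $t_0$ with $\mu(t_2)=\gamma\mu(t_0)$. Put $I=[t_0,t_2]$, $\bar\mu=\mu_*(t_0)$ and $r=\bar\mu^\kappa$. On $I$ we have $\bar\mu/2\leq\mu(t)\leq2\bar\mu$ and
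\[\cE_r(u(t))\geq\cE_{r(t)}(u(t))\geq(1+2\delta)F_0\mu(t)^8.\]
By \eqref{morrey} and Lemma \ref{relax}, $\alpha_r\geq c\bar\mu^{1-\kappa_1}$ almost everywhere on $I$. By \eqref{decay}, $\int_I\Lambda_r\leq C\bar\mu^8$.

Lemma \ref{move} now bounds $|a(t_2)-a(t_0)|$ by a fixed positive power of $\mu(t_0)$. Lemma \ref{spiral}(a) gives $\mu(t_2)=(1+o(1))\mu(t_0)$. This contradicts the choice of $t_2$ and proves \eqref{trap}. In particular, \eqref{morrey} holds for all $t<T$.

\smallskip
\emph{Step 2. The flow blows up in finite time.} By Lemma \ref{mono}, $\int|\tau|^2dv\geq D_{r(t)}\geq1$ for almost every $t$. Since $E(u(t))\geq E_*$, the energy identity gives
\[T\leq E(u_0)-E_*\leq2F_0\mu_0^8.\]

Suppose that $\mu(t)$ is bounded below by a positive constant. Then the maps $U[u(t)]$ stay in a compact set of M\"obius maps. Since $\|\p(u(t)-U[u(t)])\|_n=o(1)$, the set $\Sigma$ is empty for small $\mu_0$. This is impossible because $T<\infty$. Thus $\mu_*(t)\to0$, and $\mu(t)\to0$ by \eqref{trap}.

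Also, \eqref{trap} gives $\mu(t')\leq2\mu(t)$ for $t\leq t'$. By Lemma \ref{spiral}(b), the set of limit points of $a(t)$ is $\Gamma$.

\smallskip
\emph{Step 3. The singular set.} We may assume $\eps_1\leq E_*$ and $2F_0\mu_0^8<\eps_1$. By Lemma \ref{lower}, the ball $B_{r(t)}(a(t))$ carries energy at least $E_*$. Its complement therefore carries energy at most $2F_0\mu_0^8$. Since $r(t)\to0$, definition \eqref{sing} shows that $\Sigma$ is the set of limit points of $a(t)$. This proves (i).

For fixed $R>0$ and $t$ close to $T$, Lemma \ref{lower} and \eqref{morrey} give
\[E_*\leq\int_{B_{r(t)}(a(t))}e(u(t))\,dv\leq\int_{\rho\leq R}e(u(t))\,dv\leq E_*+2F_0R^{8/\kappa}.\]
The set $\{\rho\geq R\}$ is disjoint from $\Sigma$, so $u(t)\to u(T)$ in $C^1$ there. Letting first $t\nearrow T$ and then $R\to0$ proves (ii). Since $\mu_0$ can be arbitrarily small, the proof of Theorem \ref{main} is complete.\qed

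\medskip\noindent{\bf Remark.}
{\it The bound $n\geq37$ comes from the discriminant of $F'$, and we do not claim that it is optimal. Our construction does not decide whether $\Sigma$ is finite for $3\leq n\leq36$, or for real analytic metrics.}

\end{document}
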